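\documentclass{amsart}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tit}{\textit}

\usepackage{hyperref}

\begin{document}

\title{Every Closed Manifold is Cobordant to a Hyperbolic Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed smooth manifold of dimension at least two is cobordant to a closed connected manifold of constant curvature $-1$, and that an oriented cobordism class contains such a manifold exactly when its Pontryagin numbers vanish.
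\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cobordism and hyperbolic manifolds}

Thom computed the unoriented cobordism groups $\NN_n$ and found that they are non-zero for all $n\neq 1,3$~\cite{Tho54}. One can ask which classes contain a manifold with a given geometry. Hamrick--Royster proved that all closed flat manifolds bound~\cite{HR82}. In contrast, the hyperbolization procedures of Gromov, Davis--Januszkiewicz and Charney--Davis put a negatively curved polyhedral manifold in every class~\cite{DJ91,CD95}. Ontaneda obtained Riemannian representatives with curvature in $[-1-\varepsilon,-1]$ for any $\varepsilon>0$~\cite{Ont20}.

These procedures do not give constant curvature, where even non-bounding examples are hard to find. Chen constructed non-bounding hyperbolic manifolds in all dimensions $n\geq4$ with $n\not\equiv 3 \pmod 4$~\cite{Che25}. Recently, Bustamante--Reyes--Riolo used separability to gain control of tangent bundles in the Charney--Davis construction~\cite{BRR26}. To our knowledge, it has remained open which classes contain hyperbolic manifolds, and in dimensions $7,11,15,\dots$ whether any non-zero class does. We give a complete answer, in both the unoriented and the oriented case.

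All manifolds are smooth, and \tit{hyperbolic} means of constant curvature $-1$. Denote by $\NN_n(X)$ the group of maps from closed $n$-manifolds to a space $X$, up to unoriented bordism.

\begin{theorem}
Let $n\geq 2$ and let $X$ be path-connected. Every class in $\NN_n(X)$ is represented by a map from a closed connected hyperbolic manifold. In particular, every closed $n$-manifold is cobordant to a closed connected hyperbolic manifold.
\label{thm:unoriented}
\end{theorem}

\begin{theorem}
A closed oriented manifold of dimension $n\geq2$ is oriented cobordant to a closed connected hyperbolic manifold if and only if all its Pontryagin numbers vanish.
\label{thm:oriented}
\end{theorem}

\begin{corollary}
There are non-bounding closed hyperbolic manifolds in every dimension $n\geq4$. There are closed hyperbolic manifolds of odd Euler characteristic in every even dimension $n\geq 2$.
\end{corollary}

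One of our constructions resembles the method of Dhanauta's paper on the virtual cactus group~\cite{Dha25}. There, a complex is cut along its hyperplanes and copies of it are reglued according to the types of the hyperplanes, so that unwanted self-contacts disappear in a finite cover. We cut an arithmetic hyperbolic manifold along a symmetric family of hypersurfaces, and index the copies by a product of surface groups in place of $(\Z/2\Z)^L$. The resulting cover has a proper map to $\R^n$. When we pull back a large immersed region of $\R^n$ along this map, its self-overlaps disappear in a finite cover of the arithmetic manifold.

We then show that each class of even Euler characteristic contains a manifold $Y_+\cup Y_-$ that can be folded into a quotient of $\R^n$ by a finite group. The two halves pull back to hyperbolic manifolds $Z_+$ and $Z_-$ with isometric collars. We embed $Z_-$ in a finite cover, cut it out, and glue in $Z_+$. A count of fixed points supplies a manifold of odd Euler characteristic, which accounts for the remaining classes.

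Several ingredients come from elsewhere. Regluing along arithmetic hypersurfaces goes back to Millson~\cite{Mil76}. Pulling back along a symmetric map is the technique of Charney--Davis~\cite{CD95}, whose target is a torus. The folds come from Po\'enaru and Eliashberg~\cite{Poe66,Eli70}. Further attributions are given where they apply.

Thom showed that $\NN_n(X)\to H_n(X;\Z/2\Z)$ is onto~\cite{Tho54}, so we also obtain a hyperbolic form of his realization theorem.

\begin{corollary}
Every mod $2$ homology class of degree $n\geq2$ in a path-connected space is the image of the fundamental class of a closed connected hyperbolic manifold.
\end{corollary}

For $n=2$, both theorems follow by adding handles to a surface. \textbf{From now on, $n\geq3$.}

\section{Definitions}
\label{sec:definitions}

\subsection{Bordism}
\label{sec:bordism}

If $X$ is a finite complex, the class of $h:Y\to X$ in $\NN_n(X)$ is determined by the \tit{Stiefel--Whitney numbers} $\langle w_{i_1}\cdots w_{i_k}h^*a,[Y]\rangle$, where $a\in H^*(X;\Z/2\Z)$~\cite[Section 17]{CF64}. These numbers are bordism invariants, and so is the parity of $\chi(Y)$. It follows that $\NN_n$ is finite, and that a degree $d$ cover of $M$ has class $d[M]\in\NN_n$. For connected $X$, we regard $\NN_n$ as a subgroup of $\NN_n(X)$ using constant maps.

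An oriented cobordism class is determined by its Stiefel--Whitney and Pontryagin numbers~\cite{Wal60}. The Pontryagin forms of a metric of constant curvature vanish, so the condition in Theorem~\ref{thm:oriented} is necessary.

\subsection{Folded manifolds}

Let $r=\lfloor n/2\rfloor$. Denote by $V$ the Euclidean space $\CC^r$ if $n$ is even, and $\CC^r\oplus\R$ if $n$ is odd. Throughout, $m\geq4$ is a power of $2$ and $\zeta=e^{i\pi/m}$. Let $F_m<O(n)$ be the finite group generated by the maps $z\mapsto\zeta z$ and $z\mapsto\bar z$ in each complex coordinate, the permutations of the complex coordinates, and the sign change of the real coordinate if there is one. Note that $F_m<F_{2m}$.

Let $F\leq F_m$. For a principal $F$-bundle $\widehat Y\to Y$, write $V_Y=(\widehat Y\times V)/F$ for the associated flat vector bundle.

\begin{definition}
A closed $n$-manifold $Y$ is \tit{$F$-folded} if it is equipped with a principal $F$-bundle $\widehat Y$, a continuous equivariant map $f:\widehat Y\to V$, and a decomposition $Y=Y_+\cup Y_-$ into compact $n$-dimensional submanifolds meeting along their common boundary, such that
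\begin{itemize}
    \item $f$ restricts to an immersion over $Y_+$ and to an immersion over $Y_-$,
    \item $f(y,t)=f(y,-t)$ over some bicollar $\partial Y_-\times[-1,1]$,
    \item $Y_-$ and the bicollar lie in the interior of a disjoint union of closed balls in $Y$.
\end{itemize}
\end{definition}

\subsection{Arithmetic lattices and flats}
\label{sec:lattices}

Let $K=\Q(\zeta+\zeta^{-1})\subset\R$ and let $\OO$ be its ring of integers. The field $K$ contains $\cos(\pi/m)$ and $\sin(\pi/m)$, so the matrices in $F_m$ have entries in $K$. Suppose $u\in K$ is negative and all its other Galois conjugates are positive. On $\R\oplus V$, consider the form
$$q=ux_0^2+x_1^2+\dots+x_n^2$$
and its bilinear form $\langle\cdot,\cdot\rangle$. We take $\Hy^n$ to be one sheet of $\{q=-1\}$. Its isometry group is the subgroup $O^+(q)$ preserving this sheet. The group $F_m$ fixes the point $o\in\Hy^n$ orthogonal to~$V$.

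A lattice is \tit{$m$-arithmetic} if it is commensurable with $O^+(q,\OO)$ for some such $u$. We use the same word for the quotient of $\Hy^n$ by a torsion-free lattice of this kind. These lattices are cocompact and are commensurated by $O^+(q,K)$, hence by $F_m$.

A discrete group is \tit{convex cocompact} if it acts cocompactly on a non-empty closed quasiconvex subset of $\Hy^n$. Equivalently, its quotient of $\Hy^n$ becomes compact when the conformal boundary is added. A subgroup is \tit{separable} if it is an intersection of finite index subgroups. We use the following consequence of virtual specialness.

\begin{theorem}[Bergeron--Haglund--Wise~\cite{BHW11}]
In a cocompact arithmetic lattice defined by a quadratic form, and in particular in an $m$-arithmetic lattice, every convex cocompact subgroup is separable.
\label{thm:BHW}
\end{theorem}

Let $\Phi\subset V$ consist of the vectors $\zeta^j$ in each complex factor, together with $\pm1$ in the real factor if there is one. This set spans $V$ and is $F_m$-invariant. A \tit{flat} is an intersection of one or more of the hyperplanes $\alpha^\perp\cap\Hy^n$ with $\alpha\in\Phi$. Every flat $P$ contains $o$ and has a normal space $P^\perp\subset V$.

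For an $m$-arithmetic lattice $\Gamma$, denote by $\Gamma_P$ the subgroup fixing $P^\perp$ pointwise. It acts cocompactly on $P$, because $P$ is defined over $K$. If $P\subset Q$, then $\Gamma_P\leq\Gamma_Q$.

The number $\sinh d(x,P)$ is the norm of the projection of $x$ to $P^\perp$. Since $(P\cap Q)^\perp=P^\perp+Q^\perp$ and there are finitely many flats, there is a constant $c\geq1$ such that
\begin{equation}
d(x,P\cap Q)\leq\max\{d(x,P),d(x,Q)\}+c
\label{eq:angle}
\end{equation}
for all flats $P,Q$ and all $x\in\Hy^n$.

\subsection{Chains of convex sets}

We need a standard local-to-global principle in the following form.

\begin{lemma}
Let $L\geq9$. Let $C_0,\dots,C_l$ be closed convex subsets of $\Hy^n$ such that consecutive sets intersect and $d(C_{j-1},C_{j+1})\geq L$ for $0<j<l$. Then $d(C_0,C_l)\geq(l-1)(L-8)$, and every geodesic segment from $C_0$ to $C_l$ lies within distance $15$ of $\bigcup C_j$.
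\label{lemma:chain}
\end{lemma}

\begin{proof}
Fix $x\in C_0$ and $y_l\in C_l$, and pick $y_j\in C_j\cap C_{j+1}$ for $j<l$. Let $g_j$ be a unit speed ray from $x$ through $y_j$. Let $p_j$ be the point of $C_j$ nearest to $x$ and put $t_j=d(x,p_j)$.

For $y\in C_j$, the angle $\angle xp_jy$ is at least $\pi/2$, so $[x,y]$ passes within distance $1$ of $p_j$. Its point at time $t_j$ is therefore within $2$ of $p_j$. By convexity, all its later points are within $2$ of $C_j$. In particular, $d(g_{j-1}(t_j),g_j(t_j))\leq4$.

Suppose $0<j<l$ and $t_{j-1}\leq t_j$, as is the case for $j=1$. Put $t=\max\{t_j,t_{j+1}\}$. We can travel from $C_{j-1}$ to $C_{j+1}$ through $g_{j-1}(t_j)$, $g_j(t_j)$ and $g_j(t)$, so $L\leq 2+4+(t-t_j)+2$. Thus $t_{j+1}\geq t_j+L-8$. By induction this holds for all $0<j<l$, which proves the first claim.

Rays from $x$ that are within $4$ at time $t_i$ are within $2\sinh(2)e^{t-t_i}<8e^{t-t_i}$ at time $t\leq t_i$. For $t_j\leq t\leq t_{j+1}$, we get $d(g_l(t),g_j(t))\leq\sum_{i>j}8e^{t-t_i}<13$, while $d(g_j(t),C_j)\leq2$. After time $t_l$, the segment $[x,y_l]$ is within $2$ of $C_l$.
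\end{proof}

\section{Folded representatives for bordism classes}

We first make the tangent bundle stably flat. The argument combines the transfer of Becker--Gottlieb~\cite{BG75} with approximation of a torus normalizer by finite groups, as used by Feshbach~\cite{Fes87}.

\begin{lemma}
Let $X$ be a finite connected complex and let $\beta\in\NN_n(X)$ have even Euler characteristic. For some $m$ and some $F\leq F_m$, the class $\beta$ is represented by a manifold $Y$ with a principal $F$-bundle such that $TY$ is stably isomorphic to $V_Y$.

If $X$ is a point and $\beta$ contains an oriented manifold whose Pontryagin numbers vanish, then we can take $F<SO(n)$.
\label{lemma:flat}
\end{lemma}

\begin{proof}
Let $G=O(n)$ in the first case and $G=SO(n)$ in the second. Start with a connected representative $Y_0\to X$, which in the second case is oriented with vanishing Pontryagin numbers. We can assume $\chi(Y_0)=0$. This is automatic for odd $n$. For even $n$, connected sums with $S^1\times S^{n-1}$ and $S^2\times S^{n-2}$ change $\chi$ by $-2$ and $2$.

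For a group $H$ mapping to $G$, let $\Omega(H)$ be the bordism group of closed $n$-manifolds with a map to $BH\times X$ and a stable isomorphism from the tangent bundle to the induced bundle with fibre $V$. The Pontryagin--Thom theorem gives
$$\Omega(H)=\pi_0(BH^{-V}\wedge X_+),\qquad \Omega(H)\otimes\Q=H_n(BH\times X;\Q^w),$$
where $BH^{-V}$ is the Thom spectrum of $-V$ and $\Q^w$ is twisted by the determinant.

The class of $Y_0$ in $H_n(BG\times X;\Q^w)$ is zero. Indeed, $H^*(BO(n);\Q^w)$ vanishes for odd $n$ and consists of the multiples of the Euler class for even $n$. The ring $H^*(BSO(n);\Q)$ is generated by the Pontryagin classes and the Euler class.

Let $N$ be the normalizer in $G$ of $T=SO(2)^r$. It is classical that $G/N$ has the rational homology of a point. Consider the bundle over $Y_0$ with fibre $G/N$ associated to $TY_0$, and let $Y_1$ be the zero set of a generic section of its vertical tangent bundle. The normal bundle of $Y_1$ is this vertical bundle. Hence $TY_1$ is stably isomorphic to the pullback of $TY_0$, which has a tautological reduction to $N$. This gives a class $[Y_1]\in\Omega(N)$.

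The map $Y_1\to Y_0$ has mod $2$ degree $\chi(G/N)=1$. So the Stiefel--Whitney numbers agree, and $Y_1$ represents $\beta$. The map $H_n(BN\times X;\Q^w)\to H_n(BG\times X;\Q^w)$ is an isomorphism, and it sends the class of $Y_1$ to a multiple of the class of $Y_0$. Therefore $[Y_1]$ has finite order. Some odd multiple $\beta'$ of $[Y_1]$ has order a power of $2$, and it still represents $\beta$.

Let $N_\infty=\bigcup_m(F_m\cap G)$, with the discrete topology. It surjects onto $N/T$ and meets $T$ in $(\Z[1/2]/\Z)^r$. The homotopy fibre of $BN_\infty\to BN$ is thus a $K(\Z[1/2]^r,1)$, which has the mod~$2$ homology of a point. It follows that the cofibre of
$$BN_\infty^{-V}\wedge X_+\to BN^{-V}\wedge X_+$$
has no mod $2$ homology. This cofibre is bounded below, so multiplication by $2$ is an equivalence on it, and its homotopy groups have no $2$-torsion. By exactness, $\beta'$ lifts to $\Omega(N_\infty)$. Let $Y$ represent a lift. Since $Y$ is compact, the structure group reduces to some $F=F_m\cap G$.
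\end{proof}

The next lemma is an equivariant version of a weak form of Eliashberg's folding theorem~\cite{Eli70}. We derive it, using Po\'enaru's pleats~\cite{Poe66}, from two classical results.
\begin{itemize}
    \item (Gromov--Phillips~\cite{Phi70}) Let $U$ be a manifold without closed components, and let $\mathcal F$ be a foliation of a manifold $E$. Every fibrewise surjective bundle map from $TU$ to the normal bundle of $\mathcal F$ is homotopic, through such maps, to one induced by a smooth map $U\to E$ transverse to $\mathcal F$.
    \item (Smale--Hirsch~\cite{Hir59}) Two immersions of a closed $(n-1)$-manifold in $\R^n$ are regularly homotopic if their derivatives are homotopic through fibrewise injective bundle maps.
\end{itemize}

\begin{lemma}
Let $Y$ be a closed $n$-manifold with a principal $F$-bundle such that $TY$ is stably isomorphic to $V_Y$. Then $Y$ can be $F$-folded.
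\label{lemma:fold}
\end{lemma}

\begin{proof}
We treat each component separately, so assume $Y$ is connected. The Stiefel manifold $O(n+k)/O(n+1)$ is $n$-connected, hence $TY\oplus\R\cong V_Y\oplus\R$. In other words, $TY\oplus\R$ has a unit section $s$ with $s^\perp\cong V_Y$. This property is preserved by homotopies of $s$.

Let $e$ be the unit section of the summand $\R$ and let $B\subset Y$ be a closed ball. The complement of $B$ has the homotopy type of an $(n-1)$-complex, so we can assume $s=e$ there. The homotopy class of $s|_B$ relative to $\partial B$ is given by a degree.

Take a compact $n$-dimensional submanifold $Y_-$ in the interior of $B$, with an exterior collar $\partial Y_-\times[0,\pi]$ also in the interior of $B$. Let $Y_+$ be the closure of the rest of $Y$, and let $\nu$ be the unit vector field along the collar pointing away from $Y_-$. Consider the section equal to $-e$ on $Y_-$, to $e$ on $Y_+$, and to $(\sin t)\nu-(\cos t)e$ on the collar. Up to a sign depending only on $n$, its degree is that of the Gauss map of $\partial Y_-$, which is $\chi(Y_-)$. Regular neighbourhoods of non-empty finite graphs realize every integer. So we can assume that $s$ has this form, with $Y_-\neq\varnothing$.

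Over $Y_+$ and $Y_-$ we now have $TY=s^\perp\cong V_Y$. Neither piece has a closed component. Apply the Gromov--Phillips theorem to the horizontal foliation of the flat bundle $V_Y$, starting from the zero section. We get equivariant immersions $f_\pm:\widehat Y|_{Y_\pm}\to V$ whose derivatives are homotopic to the given isomorphisms.

It remains to fill in the collar. We do this on one sheet of $\widehat Y$ over $B$ and extend equivariantly. On the collar, $s^\perp$ is spanned by $T\partial Y_-$ and the vector $(\cos t)\nu+(\sin t)e$. This vector is the outward normal of $Y_-$ at $t=0$, and the outward normal of $Y_+$ at $t=\pi$. By the Smale--Hirsch theorem, there is a regular homotopy $g_\tau:\partial Y_-\to V$ from $g_0=f_+|_{\partial Y_+}$ to $g_1=f_-|_{\partial Y_-}$. Let $\nu_\tau$ be the continuous family of unit normals that points out of $Y_+$ at $\tau=0$. Comparing orientations along the collar shows that $\nu_1$ points out of $Y_-$.

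Choose a small $\eta>0$, and then a fine subdivision $0=\tau_0<\dots<\tau_k=1$. Divide the collar into $2k$ cylinders. Starting at $Y_+$, map them alternately by linear interpolation from $g_{\tau_j}$ to $g_{\tau_j}+\eta\nu_{\tau_j}$, and from $g_{\tau_j}+\eta\nu_{\tau_j}$ to $g_{\tau_{j+1}}$. Maps of the first kind are immersions because $\eta$ is small. Maps of the second kind are immersions because they are $C^1$-close to the reverses of maps of the first kind.

Consecutive cylinders lie on the same side of their common boundary. The first cylinder continues $f_+$ without a fold, and the last one continues $f_-$ without a fold. Add the cylinders of the first kind to $Y_+$ and the others to $Y_-$. With collars pulled back from $V$, this is an $F$-folding of $Y$.
\end{proof}

\section{The cover $M_\infty$}
\label{sec:cover}

Fix an $m$-arithmetic lattice $\Gamma_0$. We begin by passing to a finite cover in which the images of the flats have only their forced intersections. For the coordinate hyperplanes, subgroups of this kind appear in~\cite{CD95} and, by way of separability, in~\cite{BRR26}. Our proof is a combination argument in the manner of Gitik~\cite{Git99}.

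\begin{lemma}
For every $R>0$, there is a torsion-free, orientation-preserving, finite index subgroup $\Gamma\leq\Gamma_0$, normalized by $F_m$, such that for all flats $P,Q$ and all $\gamma\in\Gamma$,
\begin{equation}
d(P,\gamma Q)\leq R\quad\Longrightarrow\quad\gamma\in\Gamma_P\Gamma_Q.
\label{eq:clean}
\end{equation}
\label{lemma:clean}
\end{lemma}

\begin{proof}
We show by induction on $k$ that, for every $R$, this can be arranged for flats of dimension at most $k$. For $k=0$, the only flat is $\{o\}$. Use residual finiteness to exclude the non-trivial elements moving $o$ by at most $R$, pass to a torsion-free orientation-preserving subgroup, and intersect its $F_m$-conjugates.

For the inductive step, put $L=R+9$. Let $\Gamma$ work in dimensions at most $k$ with the constant $2(L+1+c)$. For the rest of the proof, flats have dimension at most $k+1$. Let $\Delta$ be generated by the groups $\Gamma_P$. It is normalized by $F_m$.

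Given $\gamma\in\Delta$ and flats $P,Q$, write $\gamma=\gamma_0\cdots\gamma_l$ with $\gamma_j\in\Gamma_{P_j}$, where $P_0=P$, $P_l=Q$ and $l\geq1$ is minimal. The sets $C_j=\gamma_0\cdots\gamma_jP_j$ run from $P$ to $\gamma Q$, and both $C_j$ and $C_{j+1}$ contain $\gamma_0\cdots\gamma_jo$.

Suppose $d(C_{j-1},C_{j+1})<L$ for some $0<j<l$. Then $P_{j-1}$ and $\gamma_jP_{j+1}$ are within $L$ of each other, and both meet $P_j$. A hyperbolic triangle has a point within $1$ of its three sides, so some point is within $L+1$ of all three sets. By~\eqref{eq:angle},
$$d\big(P_{j-1}\cap P_j,\ \gamma_j(P_j\cap P_{j+1})\big)\leq2(L+1+c).$$
Minimality gives $P_j\neq P_{j\pm1}$, so both intersections have dimension at most $k$. The inductive hypothesis gives $\gamma_j\in\Gamma_{P_{j-1}}\Gamma_{P_{j+1}}$. We can then absorb $\gamma_j$ into its neighbours, which contradicts minimality.

Thus Lemma~\ref{lemma:chain} applies. If $l\geq2$, it gives $d(P,\gamma Q)>R$, so~\eqref{eq:clean} holds for $\gamma\in\Delta$. It also shows that the union of the $\Delta$-translates of the flats is quasiconvex. Hence $\Delta$ is convex cocompact.

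By cocompactness of $\Gamma_P$ and $\Gamma_Q$, only finitely many double cosets $\Gamma_P\gamma\Gamma_Q\subset\Gamma$ satisfy $d(P,\gamma Q)\leq R$. Each is contained in $\Delta$ or disjoint from it. By Theorem~\ref{thm:BHW}, some finite index subgroup of $\Gamma$ contains $\Delta$ and misses those of the second kind. The intersection of its $F_m$-conjugates still contains $\Delta$, and it is the required group.
\end{proof}

Choose $\rho\geq1$ so that the $m$ strips $\{z\in\CC: |\langle z,\zeta^j\rangle|\leq1\}$ are pairwise disjoint in the region $|z|\geq\rho$. Choose $s_0\geq9+|\Phi|nc$ with $\sinh s_0>\rho$. \textbf{From now on, $\Gamma$ is given by Lemma~\ref{lemma:clean} with $R=2(s_0+nc)$.}

A \tit{root} is a vector $\gamma\alpha$ with $\gamma\in\Gamma$ and $\alpha\in\Phi$. Its \tit{type} is $\alpha$, and its \tit{wall} is the hyperplane orthogonal to it. The type is well defined. Indeed, if $\gamma\alpha=\alpha'\in\Phi$, then~\eqref{eq:clean} gives $\gamma=ab$ with $a\alpha'=\alpha'$ and $b\alpha=\alpha$, and so $\alpha=\alpha'$. Condition~\eqref{eq:clean} also shows that each wall projects to an embedded hypersurface in $\Hy^n/\Gamma$.

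The walls form a locally finite family. A \tit{chamber} is the closure of a component of their complement. Chambers are convex.

\begin{lemma}
Let $x\in\Hy^n$ and $s\leq s_0$. The roots whose walls are within distance $s$ of $x$ all lie in a single translate $\gamma\Phi$. These walls have a common point within distance $s+nc$ of $x$.
\label{lemma:local}
\end{lemma}

\begin{proof}
We go through these roots one at a time. We keep an element $\gamma$ and a flat $P$ such that the roots seen so far lie in $\gamma(\Phi\cap P^\perp)$ and $d(x,\gamma P)\leq s+c\operatorname{codim}P$. This is possible for the first root.

Let $\gamma'\alpha$ be the next root and let $Q$ be the wall of $\alpha$. Since $d(\gamma P,\gamma'Q)\leq R$, we have $\gamma^{-1}\gamma'=ab$ with $a\in\Gamma_P$ and $b\in\Gamma_Q$. The element $\gamma a$ agrees with $\gamma$ on $P^\perp$ and sends $\alpha$ to $\gamma'\alpha$. Replace $\gamma$ by $\gamma a$ and $P$ by $P\cap Q$. If the flat has changed, its codimension has increased, and the distance bound follows from~\eqref{eq:angle}.
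\end{proof}

\begin{lemma}
Disjoint chambers are at distance at least $9$.
\label{lemma:gap}
\end{lemma}

\begin{proof}
Suppose two chambers have interior points $x,y$ with $d(x,y)<9$. By Lemma~\ref{lemma:local}, at most $|\Phi|/2$ walls pass within $s_0$ of $x$. So for some $s=9+jnc$ with $0\leq j<|\Phi|$, the closed balls of radii $s$ and $s+nc$ about $x$ meet the same walls. These walls all contain some point $p$ of the larger ball.

A wall meeting $[x,p)$ would contain $p$, and hence $x$, which is impossible. The same holds for $[y,p)$. Therefore $p$ lies in both chambers.
\end{proof}

\begin{lemma}
There is a subgroup $\Gamma_\infty\leq\Gamma$, normalized by $F_m$, such that $M_\infty=\Hy^n/\Gamma_\infty$ is non-compact and has the following property. For every $\varepsilon>0$, there is a smooth, proper, $F_m$-equivariant map $\varphi:M_\infty\to V$ such that
\begin{enumerate}
    \item $0$ is a regular value with exactly one preimage,
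    \item the image of every chamber has diameter at most $\varepsilon$.
\end{enumerate}
\label{lemma:map}
\end{lemma}

\begin{proof}
Let $\Pi$ be the regular hyperbolic $2m$-gon with angles $\pi/m$. Draw it in the Klein model, centred at $0\in\CC$, with the midpoints of its sides on the $m$ lines $\R\zeta^j$. These are also the lines orthogonal to the vectors $\zeta^j$. Since $m$ is even, gluing opposite sides identifies all the vertices and gives a closed hyperbolic surface $\Sigma$. The $m$ lines become closed geodesics, and their lifts cut $\Hy^2$ into congruent compact polygons.

We define a map $\psi:\CC\to\Pi$. The region $|z|\geq\rho$ contains $2m$ half-strips, one for each side of $\Pi$. Map each half-strip onto its side by an affine function of the coordinate $\langle z,\zeta^j\rangle\in[-1,1]$, and map the region between consecutive half-strips to the common vertex. For $|z|\leq\rho$, put
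$$\psi(z)=a(|z|)\,z+b(|z|)\,\psi(\rho z/|z|).$$
Here $a,b\geq0$ are continuous and never both zero, $(a,b)=(1,0)$ near $0$, $(a,b)=(0,1)$ at $\rho$, and they are chosen so that the values stay in $\Pi$. The map $\psi$ commutes with the symmetries of $\Pi$. It preserves each of the $m$ lines and each open sector between them, and $\psi^{-1}(0)=\{0\}$.

Let $B=\Sigma^r$ if $n$ is even, and $B=\Sigma^r\times(\R/2\Z)$ if $n$ is odd. Define $\Psi:V\to B$ using $\psi$ in each complex coordinate and the nearest point map $\R\to[-1,1]$ in the real coordinate. This map is $F_m$-equivariant.

Given $x\in\Hy^n$, use Lemma~\ref{lemma:local} to choose $\gamma$ such that $\gamma\Phi$ contains every root $\alpha$ with $|\langle x,\alpha\rangle|\leq\rho$. Let $v$ be the projection of $\gamma^{-1}x$ to $V$, and set $\varphi_0(x)=\Psi(v)$.

We check that another choice $\gamma'$, with projection $v'$, gives the same value. Let $\alpha\in\Phi$. If $\langle v,\alpha\rangle$ or $\langle v',\alpha\rangle$ has absolute value at most $\rho$, then $\gamma\alpha=\gamma'\alpha$ because types are well defined, and so the two numbers are equal. This settles the real coordinate. Now let $z,z'$ be corresponding complex coordinates of $v,v'$. If either has modulus at most $\rho$, then $z=z'$. Otherwise, they either lie in no strip, or lie in the same strip with the same value of $\langle\cdot,\zeta^j\rangle$. In both cases they have the same image in $\Sigma$.

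Since $\sinh s_0>\rho$, a single $\gamma$ can be used on a neighbourhood of any point. Thus $\varphi_0:\Hy^n\to B$ is continuous. It is $\Gamma$-invariant and $F_m$-equivariant, it is a diffeomorphism near $o$, and the preimage of $\Psi(0)$ is $\Gamma o$.

Lift $\varphi_0$ to the universal cover $\widetilde B$, and let $\Gamma_\infty$ be the kernel of the induced homomorphism $\Gamma\to\pi_1B$. We obtain an $F_m$-equivariant map $M_\infty\to\widetilde B$. It is proper, because $\Gamma/\Gamma_\infty$ acts cocompactly on the source and properly on the target. The base point has a single preimage, at which the map is a local diffeomorphism. So the map has degree $\pm1$ and is onto, and $M_\infty$ is non-compact.

On the interior of a chamber, each surface coordinate of $\varphi_0$ avoids the $m$ closed geodesics, and the circle coordinate avoids $0$. Hence the images of chambers in $\widetilde B$ have uniformly bounded diameter. Compose with the inverse of the exponential map at the base point, which is an equivariant $1$-Lipschitz diffeomorphism $\widetilde B\to V$. Call the result $\varphi_1$.

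Approximate $\varphi_1$ by a smooth map that agrees with it near its zero and differs from it by less than $\min\{1,|\varphi_1|/2\}$ elsewhere. Average over $F_m$ and multiply by a small positive constant to get $\varphi$.
\end{proof}

\begin{rem}
The manifold $M_\infty$ is obtained by cutting $\Hy^n/\Gamma$ along the images of the walls and regluing copies indexed by $\pi_1B$. Crossing a wall multiplies the index by a generator determined by the type. This resembles the construction in~\cite[Section 3]{Dha25}, with $\pi_1B$ as the group of parameters.
\end{rem}

\section{Finite covers for immersed regions}

For a map $f:U\to V$, denote by $U\times_VM_\infty$ the set of pairs $(y,x)$ with $f(y)=\varphi(x)$. If $f$ is a local diffeomorphism, then so is the projection of this set to $M_\infty$. We give the set the induced hyperbolic metric.

\begin{lemma}
Let $f:U\to V$ be a local diffeomorphism and let $U_0\subset U$ be compact. Let $\varphi$ be as in Lemma~\ref{lemma:map}, with $\varepsilon$ sufficiently small. Then the projection $U_0\times_VM_\infty\to M_\infty$ lifts to an embedding into a covering space of $M_\infty$ that has finitely many components, all convex cocompact.
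\label{lemma:embed}
\end{lemma}

\begin{proof}
Give $U$ the metric pulled back from $V$. Choose $\varepsilon$ so that the closed $3\varepsilon$-neighbourhood of $U_0$ is compact, and each $y\in U_0$ has a neighbourhood that $f$ maps diffeomorphically onto the open ball of radius $3\varepsilon$ about $f(y)$.

Let $\widetilde U=U\times_V\Hy^n$ and $\widetilde U_0=U_0\times_V\Hy^n$. The projection $p:\widetilde U\to\Hy^n$ is a $\Gamma_\infty$-equivariant local homeomorphism. Two continuous sections of $p$ over a connected set are equal as soon as they agree at one point. Define a \tit{tile} to be the image of a section over a chamber, provided this image meets $\widetilde U_0$.

Let $(y,x)\in\widetilde U_0$ and let $C$ be a chamber containing $x$. The local inverse of $f$ at $y$ defines a section of $p$ over the union of $C$ and all the chambers that meet $C$. So the tiles cover $\widetilde U_0$. By uniqueness of sections, we also get
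\begin{itemize}
    \item[($*$)] a tile and all the tiles that meet it lie in the image of a single section.
\end{itemize}

Tiles are closed and form a locally finite family. Indeed, a tile that meets a given lift of a small convex ball is determined by its chamber. The union of the tiles lies over a compact subset of $U$, so $\Gamma_\infty$ acts cocompactly on it because $\varphi$ is proper. Therefore this union has finitely many orbits of components, and each component $\mathcal T$ is cocompact under its stabilizer~$\Delta$.

Join two tiles of $\mathcal T$ by a shortest sequence $T_0,\dots,T_l$ in which consecutive tiles meet. Then $T_{j-1}$ and $T_{j+1}$ are disjoint. By ($*$) their chambers are disjoint, and by Lemma~\ref{lemma:gap} these chambers are at distance at least $9$. If $l\geq2$, Lemma~\ref{lemma:chain} shows that $p(T_0)$ and $p(T_l)$ are disjoint. If $l\leq1$, then $p$ is injective on $T_0\cup T_l$ by ($*$). Hence $p$ is injective on $\mathcal T$.

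Lemma~\ref{lemma:chain} also shows that $p(\mathcal T)$ is quasiconvex. So $\Delta$ is convex cocompact, and the compact space $\mathcal T/\Delta$ embeds in $\Hy^n/\Delta$. Take the disjoint union of these manifolds, one for each orbit of components.
\end{proof}

Next we pass to a finite cover. We need to control both the complement of the embedded region and the parity of the degree.

\begin{lemma}
Let $M_0$ be an $m$-arithmetic manifold containing a closed connected embedded totally geodesic hypersurface $S$. Let $W\to M_0$ be a cover with finitely many components, each convex cocompact and non-compact. Let $Z\subset W$ be a compact $n$-dimensional submanifold such that no component of $W-Z$ has compact closure.

Then $Z\to M_0$ lifts to an embedding into a connected finite cover $M'$ of $M_0$ such that $M'-Z$ is connected. The parity of the degree of $M'$ can be prescribed.
\label{lemma:finite}
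\end{lemma}

\begin{proof}
Add the component $\Hy^n/\pi_1S$ to $W$. It contains a copy of $S$, and we put $Z'=Z\sqcup S$. The space $W-Z'$ has finitely many components, and each of them accumulates on the conformal boundary. So each contains a small half-space whose closure embeds in the conformal compactification of $W$.

Take such half-spaces in two different components, and lift them to half-spaces $B_1,B_2\subset\Hy^n$. Pairs of fixed points of elements of $\pi_1M_0$ are dense in $\partial\Hy^n\times\partial\Hy^n$. So some $g\in\pi_1M_0$ maps the closure of $\Hy^n-B_1$ onto a half-space inside $B_2$. Shrink $B_2$ to this half-space. Remove the interiors of the two half-spaces from $W$ and glue the boundary hyperplanes by $g$.

This operation is Klein's combination. The result is again a cover of $M_0$. Its components are non-compact, and they are compactified by their conformal boundaries. The complement of $Z'$ has one component fewer. Repeating the operation, we can assume that $W-Z'$, and hence $W$, is connected.

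Choose a compact subset of $W$ that contains a regular neighbourhood $\mathcal U$ of $Z'$, together with paths in $W-Z'$ joining all components of $\mathcal U-Z'$. The group $\pi_1W$ is separable by Theorem~\ref{thm:BHW}. By Scott's criterion~\cite{Sco78}, every compact subset of $W$ therefore embeds in an intermediate finite cover. Let $M'$ be such a cover for our subset, and let $d$ be its degree. Every component of $M'-Z'$ meets $\mathcal U$, so $M'-Z'$ is connected. So is $M'-Z$.

To change the parity, cut both $M'$ and $M_0$ along $S$. In each case the new boundary is the unit normal bundle of $S$. Glue each vector $v$ in the first boundary to $-v$ in the second. We get a cover of $M_0$ of degree $d+1$ containing $Z$. Each piece of the cut $M_0$ is attached to the connected set $M'-Z'$, so this cover and the complement of $Z$ in it are connected.
\end{proof}

\section{A manifold of odd Euler characteristic}

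We detect the parity of the Euler characteristic by counting finite subgroups, in the spirit of Brown~\cite{Bro74}. The model is the diagonal action of $\{\pm1\}^{n+1}$ on $\R P^n$, which has $n+1$ fixed points.

\begin{lemma}
Let $n$ be even. For every $m$, there is an $m$-arithmetic $n$-manifold that has odd Euler characteristic and contains a closed embedded totally geodesic hypersurface.
\label{lemma:odd}
\end{lemma}

\begin{proof}
We first choose the form $q$. By Weber's theorem~\cite{Web86}, the class number of $K$ is odd and the units of $\OO$ realize all patterns of signs at the real places. The only prime above $2$ is generated by $\varpi=2+\zeta+\zeta^{-1}$, which is totally positive and has norm $2$. The prime $3$ is inert, since it generates $(\Z/2m\Z)^\times/\{\pm1\}$. The element $\varpi$ is not a square in the field $\kappa=\OO/3\OO$, because its norm is not a square modulo $3$.

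Let $A=\OO[1/2]$. Its class group has odd order. By Dirichlet's theorem, $A^\times/(A^\times)^2$ has order $2^{[K:\Q]+1}$. It follows that a unit of $A$ is determined up to squares by its signs and its square class in $\kappa$, and that all combinations occur. Choose $u\in A^\times$ that is negative, has all other conjugates positive, and is a square in $\kappa$.

Let $\Lambda=A^{n+1}$ with the form $q$, and let $G=O(q,A)$. Regard $\Hy^n$ as the space of negative lines, so that $G$ acts on it with kernel $\{\pm1\}$. Let $\mathcal B$ be the barycentric subdivision of the Bruhat--Tits building of $SO(q)$ over the completion $K_\varpi$. It is a locally finite CAT(0) complex on which $O(q,K_\varpi)$ acts cocompactly with compact open stabilizers~\cite{Tit79}. Since $q$ is anisotropic over $K$, the group $G$ acts properly and cocompactly on $\Hy^n\times\mathcal B$~\cite{Bor63}.

Let $I$ be the set of isometries $\lambda:\Lambda/3\Lambda\to\kappa^{n+1}$, where the target carries the sum of squares. This set is finite, and it is non-empty because $u$ is a square in $\kappa$. The stabilizer in $G$ of any $\lambda$ is the congruence subgroup of level $3$, which is torsion-free by Minkowski's argument. Thus $G$ acts freely on $\Hy^n\times\mathcal B\times I$, with compact quotient $\mathcal M$.

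Over each open cell $\sigma$ of $G\backslash(\mathcal B\times I)$, the space $\mathcal M$ is a product $M_\sigma\times\sigma$. Here $M_\sigma$ is the quotient of $\Hy^n$ by the stabilizer of a lift of $\sigma$. This stabilizer is torsion-free and commensurable with $O(q,\OO)$, so $M_\sigma$ is an $m$-arithmetic manifold.

The diagonal group $E=\{\pm1\}^{n+1}$ acts on $\kappa^{n+1}$, hence on $I$ and on $\mathcal M$. Let us compute the fixed set $\mathcal M^E$. The class of $(x,b,\lambda)$ is fixed exactly when, for each $e\in E$, some $\theta(e)\in G$ fixes $(x,b)$ and reduces to $\lambda^{-1}e\lambda$ modulo $3$. Such an element is unique, so $\theta:E\to G$ is a homomorphism. We therefore classify, up to the action of $G$, the pairs $(\theta,\lambda)$ in which $\theta$ is a homomorphism with $\theta(e)\equiv\lambda^{-1}e\lambda$.

Since $2$ is invertible in $A$, the module $\Lambda$ is the orthogonal sum of the eigenmodules of $\theta$. Reduction modulo $3$ shows that these are rank one modules $\Lambda_0,\dots,\Lambda_n$, where $\lambda$ sends $\Lambda_i$ to the $i$-th axis. Each $\Lambda_i$ is projective and isomorphic to its dual. It is thus free, because the class group has odd order. The value of $q$ on a generator is a unit $u_i$.

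Each $u_i$ is a square in $\kappa$ and is positive at every real place other than the given one. At the given place, exactly one of them, say $u_j$, is negative. After rescaling the generators, $u_j=u$ and $u_i=1$ for $i\neq j$.

If two pairs have the same index $j$, then some element of $G$ matches their generators. The two maps $\lambda$ then differ by signs on the axes, which we can correct by an element of $\theta(E)$. Every index $j$ occurs, as we see by starting from the standard basis of $\Lambda$ and permuting the axes of $\kappa^{n+1}$. Finally, an element of $G$ that stabilizes a pair acts by $\pm1$ on each $\Lambda_i$ and is trivial modulo $3$, so it is the identity. There are thus exactly $n+1$ orbits of pairs, and all of them are free.

Each group $\theta(E)$ fixes a single point of $\Hy^n$ and a non-empty convex subcomplex of $\mathcal B$. So $\mathcal M^E$ is a disjoint union of $n+1$ contractible complexes, which are finite by compactness. Its Euler characteristic is $n+1$, and so it has an odd number of cells.

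Since $\mathcal B$ is subdivided, a cell $\sigma$ preserved by $E$ is fixed pointwise, and then $E$ acts isometrically on $M_\sigma$. The cells of $\mathcal M^E$ correspond to the fixed points in these manifolds. Hence some $M_\sigma$ has an odd number of fixed points. As $E$ is a $2$-group, $\chi(M_\sigma)\equiv\chi(M_\sigma^E)\equiv1\pmod2$.

At a fixed point, some element of $E$ acts as the reflection in a positive line $\Lambda_i$. A component of the fixed set of this element in $M_\sigma$ is the required hypersurface.
\end{proof}

\section{Every class contains a hyperbolic manifold}

\begin{lemma}
Let $F\leq F_m$, let $Y$ be $F$-folded, and let $h$ be a map from $Y$ to a finite connected complex $X$. Let $M_0$ be an $m$-arithmetic manifold containing a closed embedded totally geodesic hypersurface. Then each of the classes
$$[Y,h],\qquad[Y,h]+[M_0]$$
in $\NN_n(X)$ is represented by a closed connected hyperbolic manifold $M_Y$. If $F<SO(n)$ and $M_0$ is orientable, then $M_Y$ is orientable.
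\label{lemma:reglue}
\end{lemma}

\begin{proof}
After a homotopy, $h$ maps the balls containing $Y_-$ and the bicollar to a single point. Choose a sheet of $\widehat Y$ over each ball, so that $f$ gives an immersion $Y_-\to V$.

Apply Section~\ref{sec:cover} with $\Gamma_0=\pi_1M_0$. Choose $\varphi$ so that Lemma~\ref{lemma:embed} holds for the interior $U$ of $Y_-$ and the set $U_0$ obtained from $Y_-$ by removing the part $|t|<1/2$ of the collar. The collar coordinate $|t|$ is a smooth function on the part of $U\times_VM_\infty$ over the open collar. Pick a regular value $t_0\in(1/2,1)$. Delete the part $|t|<t_0$ from $Y$ and glue $(y,t_0)$ to $(y,-t_0)$. This does not change $[Y,h]$, and we keep the same notation. The fold is now transverse to $\varphi$, on all sheets by equivariance.

Define
$$Z_\pm=\big(\widehat Y|_{Y_\pm}\times_VM_\infty\big)/F.$$
The action of $F$ is free and $\varphi$ is proper. So these are compact hyperbolic manifolds with a common smooth boundary. The symmetry $t\mapsto-t$ gives an isometry between neighbourhoods of this boundary in $Z_+$ and in $Z_-$, compatible with the projections to $M_\infty/F$. Our choice of sheets identifies $Z_-$ with $Y_-\times_VM_\infty$.

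\smallskip
Step 1: The manifold $Z_+\cup Z_-$ represents $[Y,h]$.

Reparametrize the bicollar by $t\mapsto t|t|$ near $t=0$. This makes $f$ smooth and transverse to $\varphi$. Consider the vector bundle with fibre $V$ over $(\widehat Y\times M_\infty)/F$, and its sections
$$(y,x)\mapsto\tau f(y)-\varphi(x),\qquad 0\leq\tau\leq1.$$
For $\tau=1$, the zero set is $Z_+\cup Z_-$. For $\tau=0$, it is $Y$ by Lemma~\ref{lemma:map}(1). Both sections are transverse to the zero section. The zero set of the whole homotopy is compact because $\varphi$ is proper. A compactly supported perturbation, fixed at both ends, turns it into a cobordism. This cobordism maps to $Y$, and hence to $X$.

\smallskip
Step 2: Cutting and regluing.

By Lemma~\ref{lemma:embed}, $Z_-$ embeds in a cover $W$ of $M_\infty$ with finitely many components, all convex cocompact. They are non-compact because $M_\infty$ is. Call a component of $W-Z_-$ a \tit{hole} if it has compact closure, and let $Z$ be the union of $Z_-$ and the holes. Lemma~\ref{lemma:finite} embeds $Z$, with connected complement, in a cover $M'$ of $M_0$ whose degree $d$ has any prescribed parity. Let $Z_0$ be the closure of $M'-Z_-$ and set
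$$M_Y=Z_+\cup Z_0.$$
Since $Z_+$ and $Z_-$ are isometric near their boundary, $M_Y$ is a closed hyperbolic manifold. The map $Z_+\to X$ is constant on the boundary, and we extend it over $Z_0$ by this constant.

Three manifolds with a common boundary can be glued in pairs, and the three results together bound. Thus
$$[M_Y]=[Z_+\cup Z_-]+[Z_-\cup Z_0]=[Y,h]+d\,[M_0]$$
in $\NN_n(X)$.

If $F<SO(n)$, then $Z_+$ and $Z_-$ inherit orientations from $M_\infty$, and the isometry of their collars preserves these. If $M_0$ is also orientable, then the orientation of $Z_-$ extends over $M'$. In this case $M_Y$ is orientable.

\smallskip
Step 3: The manifold $M_Y$ is connected.

One component of $M_Y$ contains the connected set $M'-Z$. Any other component is a union of holes and components of $Z_+$. The holes map to $M_\infty/F$ through $W$, and $Z_+$ maps to $M_\infty/F$ by projection. These maps fit together, and the result lifts locally to a local isometry into $M_\infty$. We would thus have an open map from a non-empty closed manifold to the connected non-compact space $M_\infty/F$, which is impossible.
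\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unoriented}]
Represent the given class by a map from a connected manifold. It suffices to treat the identity map of that manifold, so we can assume $X$ is a finite connected complex. Let $\beta\in\NN_n(X)$.

Case 1: The Euler characteristic of $\beta$ is even.

By Lemmas~\ref{lemma:flat} and~\ref{lemma:fold}, $\beta$ has an $F$-folded representative for some $F\leq F_m$. The manifolds $\Hy^n/\Gamma$ of Section~\ref{sec:cover} are orientable and $m$-arithmetic, and they contain closed embedded totally geodesic hypersurfaces. Apply Lemma~\ref{lemma:reglue} with one of them as $M_0$.

Case 2: The Euler characteristic of $\beta$ is odd, so that $n$ is even.

The group $\NN_n$ is finite. So we can choose a single $m$ such that, for every $\mu\in\NN_n$ of odd Euler characteristic, $\beta+\mu$ has an $F$-folded representative with $F\leq F_m$. Let $M_0$ be given by Lemma~\ref{lemma:odd} for this $m$, and let $(Y,h)$ be such a representative of $\beta+[M_0]$. By Lemma~\ref{lemma:reglue}, the class $[Y,h]+[M_0]=\beta$ contains a closed connected hyperbolic manifold.
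\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oriented}]
Necessity was noted in Section~\ref{sec:bordism}. Suppose $Y_0$ is a closed oriented manifold whose Pontryagin numbers vanish. Its signature is zero by Hirzebruch's theorem, so $\chi(Y_0)$ is even. We can run Case 1 above with $X$ a point and $F<SO(n)$. This gives a closed connected orientable hyperbolic manifold with the same Stiefel--Whitney numbers as $Y_0$. The Pontryagin numbers of both manifolds vanish, so they are oriented cobordant by~\cite{Wal60}.
\end{proof}

\end{document}
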